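\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}

\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\db}{\bar\partial}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sing}{\operatorname{sing}}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Gleason's problem]{Gleason's problem on pseudoconvex domains\\ with real-analytic boundary}
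\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with real-analytic boundary, and let $z^0\in\Omega$. Then every $f\in A(\Omega)$ that vanishes at $z^0$ has the form $\sum_j(z_j-z_j^0)f_j$ with $f_j\in A(\Omega)$, and the same is true in $H^\infty(\Omega)$ and in the Hardy and Bergman spaces. This solves Gleason's problem for these domains in every dimension; for $n=2$, the result on $A(\Omega)$ is due to Forn\ae ss and {\O}vrelid. No sup-norm estimate for $\db$ is used. Instead, Kohn's multiplier algorithm is converted into operators that separate the boundary singularities of a holomorphic function. The result extends to smooth domains of finite ideal type and to other ideals with smooth generators. As applications, we treat domains with a small set of points of infinite type, identify the characters of $H^\infty(\Omega)$ over $\Omega$, and prove that all Hankel-type operators on $A(\Omega)$ are compact.
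\end{abstract}

\maketitle

\section{Introduction}

By a \emph{smooth domain} we mean a bounded domain $\Omega=\{\rho<0\}\subset\C^n$, $n\geq2$, where $\rho\in C^\infty(\C^n)$ is real valued and $d\rho\neq0$ on $\{\rho=0\}=\partial\Omega$. Writing $\Hol(\Omega)$ for the holomorphic functions, we consider the following spaces, where $1\leq p<\infty$:
\begin{equation}\label{eq:spaces}
\begin{split}
 &A(\Omega):=\Hol(\Omega)\cap C(\Ob),\qquad H^\infty(\Omega):=\Hol(\Omega)\cap L^\infty(\Omega),\\
 &A^p(\Omega):=\Hol(\Omega)\cap L^p(\Omega),\\
 &H^p(\Omega):=\Big\{f\in\Hol(\Omega)\ \Big|\ \limsup_{\eps\downarrow0}\int_{\{\rho=-\eps\}}|f|^p\ud S<\infty\Big\}.
\end{split}
\end{equation}
All of them are contained in $A^1(\Omega)$.

\begin{definition}
A space $X\subset\Hol(\Omega)$ has the \emph{Gleason property at} $z^0\in\Omega$ if every $f\in X$ with $f(z^0)=0$ can be written as
\begin{equation*}
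 f(z)=\sum_{j=1}^n(z_j-z_j^0)f_j(z),\qquad f_1,\dots,f_n\in X.
\end{equation*}
\end{definition}

Gleason \cite{Gleason} showed that the spectrum of a commutative Banach algebra carries analytic structure near any finitely generated maximal ideal. He asked whether the ball algebra has the above property, and the same question for other domains is known as \emph{Gleason's problem}. Leibenzon answered it for smooth convex domains (see \cite{Henkin71}). The strictly pseudoconvex case was settled by Henkin \cite{Henkin71}, Kerzman--Nagel \cite{KN} and {\O}vrelid \cite{Ovrelid}. Later positive results concern convex domains with less smoothness \cite{Grange}, $\C$-convex domains \cite{LW} and classes of Reinhardt domains \cite{BF97}. Without smoothness of the boundary there are pseudoconvex counterexamples \cite{BF98}.

For weakly pseudoconvex domains with no convexity or symmetry, the results known to us are in two variables. Beatrous \cite{Beatrous} treated the points $z^0$ lying on a complex line that meets $\partial\Omega$ only at strictly pseudoconvex points. The following theorem is due to Forn\ae ss--{\O}vrelid \cite{FO}, and Noell \cite{Noell} extended it to domains of finite type in $\C^2$:

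\begin{theorem}[\cite{FO}]\label{thm:FO}
Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain with real-analytic boundary. Then $A(\Omega)$ has the Gleason property at every point of $\Omega$.
\end{theorem}

Our main result removes the restriction on the dimension and covers all the spaces \eqref{eq:spaces}. To our knowledge it is new for every $n\geq3$.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with real-analytic boundary. Then each of the spaces $A(\Omega)$, $H^\infty(\Omega)$, $H^p(\Omega)$ and $A^p(\Omega)$, $1\leq p<\infty$, has the Gleason property at every point of $\Omega$.
\end{theorem}

The usual approach is to patch the local quotients $f/(z_j-z_j^0)$ with cut-off functions $\psi$, and then to solve equations with data $f\db\psi$ in the sup norm. Sup-norm estimates for $\db$ can fail on smooth pseudoconvex domains \cite{Sibony}. What is always available is Kohn's theorem in $L^2$-Sobolev spaces, which requires smooth data. We therefore add to $\psi f$ an explicit correction, which is H\"older continuous when $f$ is bounded, so that $\db$ of the sum has as many derivatives up to the boundary as we wish. The coefficients of the correction come from running Kohn's multiplier algorithm backwards.

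Section \ref{sec:extension} contains two more general statements, on division and on separation of singularities. In Section \ref{sec:aux} we deduce all three theorems from two propositions, which are proved in Section \ref{sec:props}. Sections \ref{sec:infinite}--\ref{sec:hankel} give applications.

\subsection*{Notation}
We write $D^\gamma$ for real partial derivatives, $\partial^\nu$ for holomorphic ones, $W^r(\Omega)$ for the $L^2$-Sobolev spaces and $C^{1/2}(\Ob)$ for the H\"older space. The letter $X$ stands for any one of the spaces \eqref{eq:spaces}, and $\widetilde X$ for the space obtained by replacing $\Hol(\Omega)$ with $C(\Omega)$ in its definition. Thus $X=\widetilde X\cap\Hol(\Omega)$, and $\widetilde X$ is a $C(\Ob)$-module containing $C(\Ob)$. For $f\in\Hol(\Omega)$, the closed set $\sing_M f\subset\partial\Omega$ consists of the points that have no neighbourhood $V$ with $f\in C^M(\Ob\cap V)$. Positive constants $c$ and $C$ may vary from line to line.

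\section{Extension to other ideals and to smooth domains}\label{sec:extension}

Real-analyticity enters only through a condition introduced by Kohn \cite{Kohn79}. The \emph{real radical} of an ideal $I$ of germs of complex-valued smooth functions at $x$ consists of the germs $h$ such that $|h|^\mu\leq|f|$ near $x$ for some $f\in I$ and some integer $\mu\geq1$.

\begin{definition}\label{def:type}
Let $x\in\partial\Omega$ and $I_0:=(\rho)$. Define $I_{k+1}$ as the real radical of the ideal generated by $I_k$ and the coefficients of the forms
\begin{equation}\label{eq:Kohnforms}
 \partial f_1\wedge\dots\wedge\partial f_j\wedge\partial\rho\wedge\db\rho\wedge(\partial\db\rho)^{n-1-j},
\end{equation}
where $0\leq j\leq n-1$ and $f_1,\dots,f_j\in I_k$. The point $x$ is of \emph{finite ideal type} if $1\in I_k$ for some $k$. We denote by $\Bad$ the set of boundary points that are not of finite ideal type.
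\end{definition}

The ideals do not depend on the choice of $\rho$ or of affine complex coordinates. Strictly pseudoconvex points satisfy $1\in I_1$. Kohn's work and that of Diederich--Forn\ae ss \cite{DF} together give:

\begin{theorem}[\cite{DF,Kohn79}]\label{thm:KDF}
If $\Omega\subset\C^n$ is a bounded pseudoconvex domain with real-analytic boundary, then $\Bad=\varnothing$.
\end{theorem}

Theorem \ref{thm:main} will be a special case of the next result. Its last hypothesis is void when $\Bad=\varnothing$.

\begin{theorem}\label{thm:division}
Let $\Omega$ be a smooth pseudoconvex domain, and let $G_1,\dots,G_m\in\Hol(\Omega)\cap C^\infty(\Ob)$ have no common zero on $\partial\Omega$. Suppose that there are an open set $U_0\supset\Bad$ and functions $\varphi_j\in C^\infty(U_0)$, holomorphic on $U_0\cap\Omega$, with $\sum_jG_j\varphi_j=1$ on $U_0\cap\Omega$.

Then a function $f\in X$ belongs to $G_1X+\dots+G_mX$ if and only if its germ at each common zero of the $G_j$ belongs to the ideal generated by their germs.
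\end{theorem}

On a strictly pseudoconvex domain, a theorem of Henkin \cite{Henkin69} splits every $f\in A(\Omega)$ into finitely many functions, each holomorphic across all but a small part of the boundary. We prove Theorem \ref{thm:division} by means of the following counterpart:

\begin{theorem}\label{thm:separation}
Let $\Omega$ be a smooth pseudoconvex domain, let $U_0,\dots,U_m$ be open sets covering $\partial\Omega$ with $\Bad\subset U_0$, and let $M\geq1$. Then there are linear operators $T_0,\dots,T_m$ on $A^1(\Omega)$, mapping each of the spaces \eqref{eq:spaces} into itself, such that for all $f\in A^1(\Omega)$
\begin{equation*}
 f=T_0f+\dots+T_mf,\qquad \sing_M T_if\subset U_i.
\end{equation*}
\end{theorem}

\begin{remark}
We do not settle Gleason's problem for all smooth pseudoconvex domains. Smooth domains of finite D'Angelo type are covered whenever Kohn's algorithm terminates on them. Whether it always does is a separate question, which we do not address.
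\end{remark}

\section{Auxiliary results; proofs of Theorems \ref{thm:main}, \ref{thm:division} and \ref{thm:separation}}\label{sec:aux}

In this section and the next, $\Omega$ is a smooth pseudoconvex domain. The only estimate for $\db$ that we need is Kohn's global regularity theorem (see also Section 6.1 of \cite{CS}):

\begin{theorem}[\cite{Kohn73}]\label{thm:Kohn}
For all integers $r\geq0$ and $1\leq q\leq n$, there is a bounded linear operator $S$ from the $\db$-closed $(0,q)$-forms with coefficients in $W^r(\Omega)$ to the $(0,q-1)$-forms with coefficients in $W^r(\Omega)$, such that $\db S\alpha=\alpha$.
\end{theorem}

We combine it with the Sobolev embedding $W^{M+n+1}(\Omega)\subset C^M(\Ob)$. The first proposition below is the core of the paper. It provides a holomorphic substitute for multiplication by a cut-off function.

\begin{proposition}\label{prop:local}
Every point $x\in\partial\Omega\setminus\Bad$ has a neighbourhood $U$ with the following property. Given $\psi\in C_c^\infty(U)$, $M\geq1$ and $\eps>0$, there are a linear operator $T$ on $A^1(\Omega)$, an integer $M'\geq M$ and a function $a\in C(\Ob)$ with $|a-\psi|\leq\eps$, such that:
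\begin{enumerate}
\item\label{it:X} $T$ maps each of the spaces \eqref{eq:spaces} into itself;
\item\label{it:psi} $Tf-\psi f\in C^M(\Ob\setminus\supp\db\psi)$ for all $f\in A^1(\Omega)$;
\item\label{it:sing} $\sing_M Tf\subset\sing_{M'}f$ for all $f\in A^1(\Omega)$;
\item\label{it:Holder} $f\mapsto Tf-af$ is bounded from $H^\infty(\Omega)$ to $C^{1/2}(\Ob)$.
\end{enumerate}
\end{proposition}

The second one is a standard consequence of Theorem \ref{thm:Kohn} and H\"ormander's Koszul complex argument \cite{Hormander}; compare \cite{HS}.

\begin{proposition}\label{prop:Koszul}
Let $G_1,\dots,G_m\in\Hol(\Omega)\cap C^\infty(\Ob)$ have no common zero on $\partial\Omega$. Suppose that $g\in\Hol(\Omega)\cap W^r(\Omega)$ belongs locally to the ideal generated by the $G_j$. Then $g=\sum_jG_jg_j$ with $g_j\in\Hol(\Omega)\cap W^r(\Omega)$.
\end{proposition}

Granting these two propositions for the moment, we prove the theorems.

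\begin{proof}[Proof of Theorem \ref{thm:separation}]
The compact set $\partial\Omega\setminus U_0$ does not meet $\Bad$. Hence there are open sets $V_1,\dots,V_L$ covering it, and functions $\psi_k\in C_c^\infty(\C^n)$ with $\psi_k=1$ on $V_k$, such that each $\supp\psi_k$ lies both in some $U_{i(k)}$ with $i(k)\geq1$ and in a neighbourhood provided by Proposition \ref{prop:local}.

Put $M_L:=M$. For $k=L,L-1,\dots,1$ in turn, apply that proposition to $\psi_k$ and $M_k$. Call the resulting operator $T^{(k)}$ and the resulting integer $M_{k-1}$, so that $M_{k-1}\geq M_k$. For $f\in A^1(\Omega)$, define
\begin{equation*}
 f^{(0)}:=f,\qquad f^{(k)}:=f^{(k-1)}-T^{(k)}f^{(k-1)}.
\end{equation*}
By induction, $\sing_{M_k}f^{(k)}$ does not meet $V_1\cup\dots\cup V_k$. Indeed, on $V_k$ this is \eqref{it:psi}, and on the earlier sets it follows from \eqref{it:sing} and the induction hypothesis. In particular $\sing_Mf^{(L)}\subset U_0$. Moreover, \eqref{it:psi} shows that $\sing_MT^{(k)}f^{(k-1)}\subset\supp\psi_k$. By \eqref{it:X}, the operators
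\begin{equation*}
 T_0f:=f^{(L)},\qquad T_if:=\sum_{k:\,i(k)=i}T^{(k)}f^{(k-1)}\quad(i\geq1)
\end{equation*}
have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:division}]
Only sufficiency needs proof. Extend the $G_j$ smoothly to $\C^n$, and put $U_i:=\{G_i\neq0\}$ for $1\leq i\leq m$. Let $\varphi_j^0:=\varphi_j$ and $\varphi^i_j:=\delta_{ij}/G_i$ for $i\geq1$. For every $0\leq i\leq m$, the functions $\varphi^i_j$ are smooth on $U_i$, holomorphic on $U_i\cap\Omega$, and satisfy $\sum_jG_j\varphi_j^i=1$ there.

Apply Theorem \ref{thm:separation} with $M=n+1$. Choose $\chi_i\in C_c^\infty(U_i)$ equal to $1$ near $\sing_MT_if$, and set
\begin{equation*}
 u_j:=\sum_{i=0}^m\chi_i\varphi_j^i\,T_if\in\widetilde X.
\end{equation*}
The form $\db u_j=\sum_i\varphi^i_j(T_if)\,\db\chi_i$ has coefficients in $C^M(\Ob)$. By Theorem \ref{thm:Kohn}, $\db u_j=\db v_j$ for some $v_j\in W^M(\Omega)\subset C(\Ob)$, and then $u_j-v_j\in X$. The function
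\begin{equation*}
 g:=f-\sum_jG_j(u_j-v_j)=\sum_i(1-\chi_i)T_if+\sum_jG_jv_j
\end{equation*}
is holomorphic and belongs locally to the ideal, by the first expression. It lies in $W^M(\Omega)$ by the second. Proposition \ref{prop:Koszul} gives $g=\sum_jG_jg_j$ with $g_j\in\Hol(\Omega)\cap W^M(\Omega)\subset A(\Omega)\subset X$. Hence $f=\sum_jG_j(u_j-v_j+g_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\Bad=\varnothing$ by Theorem \ref{thm:KDF}. Apply Theorem \ref{thm:division} with $G_j=z_j-z_j^0$ and $U_0=\varnothing$.
\end{proof}

\section{The proofs of Propositions \ref{prop:local} and \ref{prop:Koszul}}\label{sec:props}

Fix $x\in\partial\Omega\setminus\Bad$. After a translation and a unitary map, $x=0$ and the last coordinate vector $e_n$ is the inner normal at $0$. With $\rho_l:=\partial\rho/\partial z_l$, we then have $\rho_n(0)<0$. Near $0$, define
\begin{equation*}
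 \eta_l:=\rho_l/\rho_n,\qquad v_l(z):=e_l-\eta_l(z)e_n,\qquad 1\leq l\leq n-1.
\end{equation*}
The vectors $v_l(z)$ span the kernel of $\partial\rho(z)$.

We first construct cut-off functions that are almost holomorphic along
\begin{equation*}
 \{(z,\eta(z)):z\in\partial\Omega\}\subset\C^{2n-1}.
\end{equation*}
This is the lift of the boundary used by Webster \cite{Webster}; it is totally real only over the strictly pseudoconvex points. We then turn these cut-offs into operators on holomorphic functions. The first step is to restate Definition \ref{def:type} in terms of Jacobians.

\begin{lemma}\label{lem:chain}
There are smooth functions $h_0=\rho,h_1,\dots,h_J=1$ on a neighbourhood of $0$ such that each $h_k$, $k\geq1$, satisfies one of the following conditions there:
\begin{enumerate}
\item[(R)] $|h_k|^\mu\leq C(|h_0|+\dots+|h_{k-1}|)$ for some integer $\mu\geq1$;
\item[(J)] $h_k=\det(\partial g_i/\partial\bar z_j)_{i,j=1}^n$, with all $g_i\in\{h_0,\dots,h_{k-1},\eta_1,\dots,\eta_{n-1}\}$.
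\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of germs that occur in some finite sequence starting from $\rho$ and obeying these rules. Such sequences can be concatenated. By (R), therefore, $\mathcal M$ is an ideal that equals its real radical; in particular it is closed under conjugation. It suffices to show that the coefficients of \eqref{eq:Kohnforms} lie in $\mathcal M$ whenever $f_1,\dots,f_j\in\mathcal M$. Then $I_k\subset\mathcal M$ for all $k$, and so $1\in\mathcal M$.

Write $\partial\rho=\rho_n\vartheta$ with $\vartheta=dz_n+\sum_l\eta_l\,dz_l$. Since $\vartheta\wedge\vartheta=0$,
\begin{equation*}
 \partial\rho\wedge(\db\partial\rho)^s=\rho_n^{s+1}\,\vartheta\wedge\Big(\sum_l\db\eta_l\wedge dz_l\Big)^s.
\end{equation*}
Take $s=n-1-j$. The coefficients of the conjugate of \eqref{eq:Kohnforms} are thus combinations, with smooth factors, of the coefficients of the $(0,n)$-forms
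\begin{equation*}
 \db\bar f_1\wedge\dots\wedge\db\bar f_j\wedge\db\rho\wedge\db\eta_{l_1}\wedge\dots\wedge\db\eta_{l_s}.
\end{equation*}
The latter are determinants as in (J).
\end{proof}

Let $Y\subset\C^q$ be a bounded open set and $H\geq0$ a bounded function on $Y$. We say that $\sigma$ is \emph{$N$-flat for $H$} if $\sigma\in C^{N+1}(Y)$, its derivatives up to that order are bounded, and
\begin{equation*}
 |D^\gamma\db\sigma|\leq CH^N\quad\text{on }Y,\qquad|\gamma|\leq N.
\end{equation*}
The next lemma is a version, with a degenerating Jacobian, of almost holomorphic extension from a totally real manifold (compare \cite{HW}).

\begin{lemma}\label{lem:step}
Suppose that $H^2$ and $g_1,\dots,g_q$ are smooth near $\overline Y$, and that $|g_i|\leq H$. Put $\Delta:=\det(\partial g_i/\partial\bar w_j)$. Let $N\geq1$ and $\eps>0$, and let $\sigma$ be $(8N+8)$-flat for $H+|\Delta|$. Then there is a function $\sigma'$, $N$-flat for $H$, such that $|\sigma'-\sigma|\leq\eps$ on $Y$ and $\sigma'=\sigma$ outside $\supp\db\sigma$.
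\end{lemma}

\begin{proof}
On $\{\Delta\neq0\}$, let $Z_1,\dots,Z_q$ be the $(0,1)$ vector fields with $Z_ig_j=\delta_{ij}$. Their coefficients are smooth functions divided by $\Delta$, and $\db u=\sum_i(Z_iu)\,\db g_i$ for every $u$. They commute, because $[Z_i,Z_j]$ is a $(0,1)$ field that annihilates $g_1,\dots,g_q$. Define
\begin{equation*}
 Q:=\sum_{1\leq|\alpha|\leq2N}\frac{(-g)^\alpha}{\alpha!}Z^\alpha\sigma.
\end{equation*}
When $Z_i$ is applied to $\sigma+Q$, the sum telescopes, and we obtain
\begin{equation}\label{eq:telescope}
 \db(\sigma+Q)=\sum_{i=1}^q\sum_{|\alpha|=2N}\frac{(-g)^\alpha}{\alpha!}(Z^\alpha Z_i\sigma)\,\db g_i.
\end{equation}
For $\alpha\neq0$, the function $Z^\alpha\sigma$ is $\Delta^{-2|\alpha|}$ times a combination, with smooth coefficients, of derivatives of $\db\sigma$ of order less than $|\alpha|$. Hence, at the points where $H\leq|\Delta|$ and $\Delta\neq0$,
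\begin{equation}\label{eq:Zsigma}
 |D^\gamma Z^\alpha\sigma|\leq C|\Delta|^{4N+6-|\gamma|},\qquad1\leq|\alpha|\leq2N+1,\quad|\gamma|\leq N+1.
\end{equation}

Let $0<\lambda\leq1$ and $\chi:=\theta_0\big(H^2/(\lambda^2|\Delta|^2)\big)$, where $\theta_0\colon\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[1,\infty)$. Then $|D^\gamma\chi|\leq C_\lambda|\Delta|^{-3|\gamma|}$, and \eqref{eq:Zsigma} gives
\begin{equation}\label{eq:chiQ}
 |D^\gamma(\chi Q)|\leq C_\lambda|\Delta|^{N+3},\qquad|\gamma|\leq N+1.
\end{equation}
Since $\Delta$ is locally Lipschitz, $\chi Q$ extends by zero across $\{\Delta=0\}$ to a $C^{N+1}$ function. We set $\sigma':=\sigma+\chi Q$.

Clearly $\sigma'=\sigma$ outside $\supp\db\sigma$. We have $|g_i|\leq\lambda|\Delta|$ wherever $\chi\neq0$, so $|\chi Q|\leq C\lambda$ with $C$ independent of $\lambda$. Fix $\lambda$ so that $C\lambda\leq\eps$.

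It remains to check flatness. Where $H\geq\lambda|\Delta|/2$, the bound $|D^\gamma\db\sigma'|\leq CH^N$ follows from the assumption on $\sigma$ and from \eqref{eq:chiQ}. On the open set where $H<\lambda|\Delta|/2$, we have $\chi=1$. There the bound follows from \eqref{eq:telescope} and \eqref{eq:Zsigma}, because $|D^\gamma g^\alpha|\leq CH^N$ for $|\alpha|=2N$ and $|\gamma|\leq N$.
\end{proof}

We now fix the neighbourhood $U$. It is a ball centred at $0$, so small that Lemma \ref{lem:chain} holds near $\overline U$ and $\operatorname{Re}\rho_n\leq-c$ on $\overline U$. Below, $\beta$ is a multi-index with $n-1$ entries, and $1_l$ is the $l$th unit multi-index.

\begin{lemma}\label{lem:amplitudes}
Let $\psi\in C_c^\infty(U)$, $K,N\geq1$ and $\eps>0$. There are functions $a_\beta\in C^{N+1}_c(U)$, $|\beta|\leq K$, with the following properties:
\begin{enumerate}
\item $|a_0-\psi|\leq\eps$;
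\item $a_0-\psi$ and all $a_\beta$ with $\beta\neq0$ vanish outside $\supp\db\psi$;
\item for $|\beta|<K$, the forms
\begin{equation*}
 R_\beta:=\db a_\beta-\sum_l(\beta_l+1)a_{\beta+1_l}\,\db\eta_l
\end{equation*}
satisfy $|D^\gamma R_\beta|\leq C|\rho|^N$ for $|\gamma|\leq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y:=U\times B$, where $B\subset\C^{n-1}$ is a ball containing $\eta(\overline U)$. For $(z,\xi)\in Y$, put
\begin{equation*}
 H_k(z,\xi):=\big(|\xi-\eta(z)|^2+|h_0(z)|^2+\dots+|h_k(z)|^2\big)^{1/2}.
\end{equation*}
Since $H_J\geq1$, the function $(z,\xi)\mapsto\psi(z)$ is flat of every order for $H_J$. We pass from $H_k$ to $H_{k-1}$ as follows.

In case (R) we have $H_k^\mu\leq CH_{k-1}$. A function that is $\mu N'$-flat for $H_k$ is thus already $N'$-flat for $H_{k-1}$.

In case (J), regard $g_1,\dots,g_n$ as functions on $Y$, replacing any $\eta_l$ among them by $\eta_l(z)-\xi_l$. Append the $n-1$ functions $\bar\xi_l-\overline{\eta_l(z)}$. All $2n-1$ functions are bounded in modulus by $H_{k-1}$. Their Jacobian matrix with respect to $(\bar z,\bar\xi)$ is block triangular, with determinant $h_k$. As $H_k\leq H_{k-1}+|h_k|$, Lemma \ref{lem:step} turns an $(8N'+8)$-flat function for $H_k$ into an $N'$-flat function for $H_{k-1}$. This changes the function by at most $\eps/J$ and does not enlarge the support of its $\db$.

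Starting from a sufficiently high order, we arrive after $J$ steps at a function $\sigma$ that is $(N+K)$-flat for $H_0$. It satisfies $|\sigma-\psi|\leq\eps$, and $\sigma=\psi$ outside $(\supp\db\psi)\times B$. Define
\begin{equation*}
 a_\beta(z):=\frac1{\beta!}(\partial_\xi^\beta\sigma)(z,\eta(z)).
\end{equation*}
The first two assertions are clear. By the chain rule,
\begin{equation*}
 \beta!\,R_\beta=(\partial_\xi^\beta\db_z\sigma)(z,\eta(z))+\sum_l(\partial_\xi^\beta\partial_{\bar\xi_l}\sigma)(z,\eta(z))\,\db\bar\eta_l.
\end{equation*}
The third assertion follows, since $H_0(z,\eta(z))=|\rho(z)|$.
\end{proof}

We turn to the operators. Taylor's formula and $\partial\rho(z)v_l(z)=0$ give
\begin{equation*}
 \rho\Big(z+te_n+\sum_ls_lv_l(z)+u\Big)=\rho(z)+2t\operatorname{Re}\rho_n(z)+O(t^2+|s|^2+|u|)
\end{equation*}
for $z\in U$ and bounded $t\geq0$, $s\in\C^{n-1}$, $u\in\C^n$. Hence there are small constants $\tau,c_0>0$ with the following property. If $z\in U\cap\Omega$, $0\leq t\leq\tau$ and $d:=t+|\rho(z)|$, then
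\begin{equation}\label{eq:polydisc}
 cd\leq-\rho\Big(z+te_n+\sum_ls_lv_l(z)+u\Big)\leq Cd
 \quad\text{if }|s_l|\leq c_0\sqrt d,\ |u|\leq c_0d.
\end{equation}
Let $L_z^\beta:=\prod_l(\partial_l-\eta_l(z)\partial_n)^{\beta_l}$, a constant coefficient operator depending on the parameter $z$. Choose a smooth function $\theta$ equal to $1$ near $0$ and to $0$ near $\tau$. For $f\in A^1(\Omega)$ and $z\in U\cap\Omega$, put $F_0:=f$ and
\begin{equation*}
 F_\beta(z):=\frac{(-1)^{|\beta|}}{(|\beta|-1)!}\int_0^\tau\theta(t)\,t^{|\beta|-1}(L_z^\beta f)(z+te_n)\ud t,\qquad\beta\neq0.
\end{equation*}
Formally, $F_\beta=L_z^\beta\partial_n^{-|\beta|}f$, so we are dealing with a truncated microdifferential operator in the spirit of \cite{SKK}. Integration along inward segments goes back, in Gleason's problem, to Leibenzon. The point is the classical fact \cite{Stein} that a complex tangential derivative costs only half as much as a normal one.

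\begin{lemma}\label{lem:F}
The functions $F_\beta$ are smooth on $U\cap\Omega$ and have the following properties there.
\begin{enumerate}
\item\label{it:dbarF} $\db F_\beta=-\sum_l\beta_l(F_{\beta-1_l}+E_{\beta,l})\,\db\eta_l$, where $|D^\gamma E_{\beta,l}|\leq C\|f\|_{L^1}$ for all $\gamma$.
\item\label{it:growth} $|D^\gamma F_\beta|\leq C\|f\|_{L^1}|\rho|^{-2n-|\gamma|}$. If $|\beta|>4n+2|\gamma|$, then $|D^\gamma F_\beta|\leq C\|f\|_{L^1}$.
\item\label{it:bounded} If $f\in H^\infty(\Omega)$ and $\beta\neq0$, then $|F_\beta|+|\rho|^{1/2}|\nabla F_\beta|\leq C\|f\|_{L^\infty}$.
\item\label{it:member} If $f\in X$ and $b\in C_c^1(U)$, then $bF_\beta\in\widetilde X$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:dbarF} This is trivial for $\beta=0$. Otherwise, note that $(L_z^\beta f)(z+te_n)$ depends on $\bar z$ only through $\eta(z)$. Thus
\begin{equation*}
 \db\big[(L_z^\beta f)(z+te_n)\big]=-\sum_l\beta_l\,\frac{d}{dt}\big[(L_z^{\beta-1_l}f)(z+te_n)\big]\,\db\eta_l.
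\end{equation*}
Integration by parts in $t$ gives the formula, with
\begin{equation*}
 E_{\beta,l}(z):=\frac{(-1)^{|\beta|-1}}{(|\beta|-1)!}\int_0^\tau\theta'(t)\,t^{|\beta|-1}(L_z^{\beta-1_l}f)(z+te_n)\ud t.
\end{equation*}
When $|\beta|=1$, the term $F_0=f$ arises as the boundary term at $t=0$. The function $E_{\beta,l}$ involves $f$ only on a fixed compact subset of $\Omega$, whence its bounds.

\eqref{it:growth} and \eqref{it:bounded}. Suppose that $|f|\leq\Lambda|\rho|^{-\kappa}$. By the mean value inequality, this holds with $\kappa=2n$ and $\Lambda=C\|f\|_{L^1}$. For bounded $f$ it holds with $\kappa=0$ and $\Lambda=\|f\|_{L^\infty}$. Cauchy's estimates in the variables $(s,u)$ of \eqref{eq:polydisc} yield
\begin{equation*}
 |(\partial^\nu L_z^\beta f)(z+te_n)|\leq C\Lambda\,d^{-\kappa-|\nu|-|\beta|/2}.
\end{equation*}
The derivative $D^\gamma$ of $z\mapsto(L_z^\beta f)(z+te_n)$ is a combination, with bounded coefficients, of terms $(\partial^\nu L_z^{\beta'}f)(z+te_n)$ with $|\nu|\leq|\gamma|$ and $\beta'\leq\beta$. Therefore, for $\beta\neq0$,
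\begin{equation*}
 |D^\gamma F_\beta(z)|\leq C\Lambda\int_0^\tau t^{|\beta|-1}\big(t+|\rho(z)|\big)^{-\kappa-|\gamma|-|\beta|/2}\ud t.
\end{equation*}
The integral is always at most $C|\rho(z)|^{-\kappa-|\gamma|}$, and it is bounded if $|\beta|>2\kappa+2|\gamma|$. For $\kappa=0$ and $|\gamma|=1$, it is at most $C|\rho(z)|^{-1/2}$. The case $\beta=0$ of \eqref{it:growth} is Cauchy's estimate itself.

\eqref{it:member} We may assume $\beta\neq0$. For bounded $f$, part \eqref{it:bounded} and the Hardy--Littlewood lemma give $bF_\beta\in C^{1/2}(\Ob)$. This settles $A(\Omega)$ and $H^\infty(\Omega)$.

For the other spaces, define
\begin{equation*}
 \Phi_{t,s}(z):=z+te_n+c_0\sqrt t\,\sum_ls_lv_l(z),\qquad s\in\T^{n-1}.
\end{equation*}
Taking $\tau$ small, we may assume that $\Phi_{t,s}-\mathrm{id}$ has Lipschitz constant at most $\frac12$ on the ball $U$. The maps $\Phi_{t,s}$ are then uniformly bi-Lipschitz. By Cauchy's formula,
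\begin{equation*}
 |F_\beta(z)|\leq C\int_0^\tau\int_{\T^{n-1}}t^{|\beta|/2-1}|f(\Phi_{t,s}(z))|\ud s\ud t.
\end{equation*}
By Minkowski's inequality, it suffices to bound $f\circ\Phi_{t,s}$ uniformly in $t$ and $s$. In $L^p(U\cap\Omega)$ this is a change of variables.

Finally, let $f\in H^p(\Omega)$, let $\eps>0$ be small, and put $d=t+\eps$. For $z\in U\cap\{\rho=-\eps\}$, estimate $|f(\Phi_{t,s}(z))|^p$ by the mean of $|f|^p$ over the ball $B(\Phi_{t,s}(z),c_0d)$. By \eqref{eq:polydisc}, this ball lies in $\{-Cd\leq\rho<0\}$. A given point belongs to it only for $z$ in a set of surface measure $O(d^{2n-1})$. Hence
\begin{equation*}
 \int_{U\cap\{\rho=-\eps\}}|f\circ\Phi_{t,s}|^p\ud S\leq\frac Cd\int_{\{-Cd\leq\rho<0\}}|f|^p.
\end{equation*}
The right side is bounded independently of $d$, by the coarea formula.
\end{proof}

The amplitudes $a_\beta$ and the functions $F_\beta$ now fit together.

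\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $r:=M+n+1$, $N:=2n+r$ and $K:=2N+1$. With $a_\beta$ as in Lemma \ref{lem:amplitudes}, define
\begin{equation*}
 Pf:=\sum_{|\beta|\leq K}a_\beta F_\beta,
\end{equation*}
extended by zero to $\Omega\setminus U$. Lemma \ref{lem:F}\eqref{it:dbarF} and a shift of the index $\beta$ give
\begin{equation*}
 \db Pf=\sum_{|\beta|<K}F_\beta R_\beta+\sum_{|\beta|=K}F_\beta\,\db a_\beta-\sum_{|\beta|\leq K}\sum_l\beta_la_\beta E_{\beta,l}\,\db\eta_l.
\end{equation*}
All derivatives of order at most $r$ of the three sums are bounded by $C\|f\|_{L^1}$:
\begin{itemize}
\item in the first sum, the factor $|\rho|^N$ from $R_\beta$ absorbs the growth $|\rho|^{-2n-r}$ of the derivatives of $F_\beta$;
\item in the second, $K>4n+2r$, so the second bound of Lemma \ref{lem:F}\eqref{it:growth} applies;
\item the third is controlled by Lemma \ref{lem:F}\eqref{it:dbarF}.
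\end{itemize}
Thus, with $S$ from Theorem \ref{thm:Kohn}, the map $f\mapsto S\db Pf$ is bounded from $A^1(\Omega)$ to $W^r(\Omega)\subset C^M(\Ob)$. We set
\begin{equation*}
 Tf:=Pf-S\db Pf\in\Hol(\Omega),\qquad a:=a_0,\qquad M':=M+K.
\end{equation*}

Assertion \eqref{it:X} follows from Lemma \ref{lem:F}\eqref{it:member}. Assertion \eqref{it:psi} holds because $Pf=\psi f$ outside $\supp\db\psi$. Assertion \eqref{it:Holder} follows from Lemma \ref{lem:F}\eqref{it:bounded} and the Hardy--Littlewood lemma.

For \eqref{it:sing}, let $y\in\partial\Omega\setminus\sing_{M'}f$. If $y\notin U$, then $Pf$ vanishes near $y$. If $y\in U$, the points $z+te_n$, with $z\in\Ob$ close to $y$ and $0\leq t\leq\tau$, stay in a compact subset of $\Ob\setminus\sing_{M'}f$. Since $F_\beta$ involves at most $K$ derivatives of $f$ at these points, it is of class $C^M$ up to the boundary near $y$. So are $Pf$ and $Tf$.
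\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Koszul}]
The common zero set $\mathcal Z$ of the $G_j$ is a compact analytic subset of $\Omega$, hence finite. We work with forms taking values in the exterior algebra of $\C^m$. Let $\iota$ denote contraction with $G=(G_1,\dots,G_m)$, so that $\iota^2=0$ and $\iota$ commutes with $\db$. Off $\mathcal Z$, the vector $\omega:=\overline G/|G|^2$ satisfies $\iota(\omega\wedge\alpha)+\omega\wedge\iota\alpha=\alpha$.

Patching $g\omega$ with local holomorphic solutions near $\mathcal Z$, we obtain a smooth $\C^m$-valued function $\gamma_1$ with $\iota\gamma_1=g$. It is holomorphic near $\mathcal Z$ and equals $g\omega$ near $\partial\Omega$. Define $\gamma_{k+1}:=\omega\wedge\db\gamma_k$, which vanishes near $\mathcal Z$. Inductively, $\iota\db\gamma_k=0$ and $\iota\gamma_{k+1}=\db\gamma_k$. Near $\partial\Omega$, each $\gamma_k$ is $g$ times a form that is smooth up to the boundary, so $\gamma_k$ has coefficients in $W^r(\Omega)$. Also $\gamma_k=0$ for $k>m$.

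Put $u_k:=0$ for $k>m$. For $k=m,m-1,\dots,2$, use Theorem \ref{thm:Kohn} to solve $\db u_k=\gamma_k-\iota u_{k+1}$ in $W^r(\Omega)$. This is possible because
\begin{equation*}
 \db(\gamma_k-\iota u_{k+1})=\iota\gamma_{k+1}-\iota(\gamma_{k+1}-\iota u_{k+2})=0.
\end{equation*}
The same identity with $k=1$ shows that $(g_1,\dots,g_m):=\gamma_1-\iota u_2$ is holomorphic, and $\sum_jG_jg_j=\iota\gamma_1=g$.
\end{proof}

\section{Domains with points of infinite type}\label{sec:infinite}

Theorem \ref{thm:division} allows $\Bad$ to be non-empty. This extends the theorem of Beatrous \cite{Beatrous} to all dimensions and weakens its hypothesis of strict pseudoconvexity:

\begin{corollary}
Let $\Omega\subset\C^n$ be a smooth pseudoconvex domain and $z^0\in\Omega$. If some complex hyperplane through $z^0$ does not meet $\Bad$, then all the spaces \eqref{eq:spaces} have the Gleason property at $z^0$. This is the case for every $z^0\in\Omega$ if $\Bad$ has zero two-dimensional Hausdorff measure.
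\end{corollary}

\begin{proof}
Let the hyperplane be $\{\ell=0\}$, where $\ell(z)=\sum_jc_j(z_j-z_j^0)$. Apply Theorem \ref{thm:division} with $G_j=z_j-z_j^0$, $U_0=\{\ell\neq0\}$ and $\varphi_j=c_j/\ell$.

For the last claim, consider the vectors $(c_1,\dots,c_n)$ for which $\ell$ has a zero $w\in\Bad$. Solving $\ell(w)=0$ for a coefficient $c_j$ with $w_j\neq z^0_j$, we see that they are covered by $n$ locally Lipschitz images of subsets of $\Bad\times\C^{n-1}$. They thus form a Lebesgue null set in $\C^n$.
\end{proof}

\section{Characters of the algebra of bounded holomorphic functions}\label{sec:spectrum}

Gleason's question arose from the study of spectra. For $H^\infty(\Omega)$, our results describe the part of the spectrum that lies over $\Omega$:

\begin{corollary}
Let $\Omega$ be a smooth pseudoconvex domain with $\Bad=\varnothing$, for instance one with real-analytic boundary. If a character $\phi$ of $H^\infty(\Omega)$ satisfies $z^0:=(\phi(z_1),\dots,\phi(z_n))\in\Omega$, then $\phi$ is evaluation at $z^0$. In particular, the point evaluations form an open subset of the spectrum.
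\end{corollary}

\begin{proof}
By Theorem \ref{thm:division}, $f-f(z^0)=\sum_j(z_j-z_j^0)f_j$ with $f_j\in H^\infty(\Omega)$. Applying $\phi$ gives $\phi(f)=f(z^0)$. The set of evaluations is therefore the preimage of $\Omega$ under the continuous map $\phi\mapsto(\phi(z_1),\dots,\phi(z_n))$.
\end{proof}

\section{Hankel-type operators}\label{sec:hankel}

For $\psi\in C(\Ob)$, consider the operator
\begin{equation*}
 \Gamma_\psi\colon A(\Omega)\to C(\Ob)/A(\Omega),\qquad\Gamma_\psi f:=\psi f+A(\Omega).
\end{equation*}
Such operators were studied by Cole--Gamelin \cite{CG}. A uniform algebra for which they are all compact is called \emph{strongly tight}. For strictly pseudoconvex domains, this property of $A(\Omega)$ follows from integral solution formulas for $\db$; see \cite{CG,Saccone}. Saccone, building on work of Bourgain, drew the following consequences:

\begin{theorem}[\cite{Saccone}]\label{thm:Saccone}
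If $A$ is a strongly tight uniform algebra, then $A$ and $A^*$ have the Dunford--Pettis property, $A$ has Pe{\l}czy\'nski's property \textup{(V)}, and $A^*$ is weakly sequentially complete.
\end{theorem}

Proposition \ref{prop:local} supplies the hypothesis on our domains:

\begin{corollary}
Let $\Omega$ be a smooth pseudoconvex domain with $\Bad=\varnothing$, for instance one with real-analytic boundary. Then $\Gamma_\psi$ is compact for every $\psi\in C(\Ob)$. Consequently, $A(\Omega)$ has all the properties listed in Theorem \ref{thm:Saccone}.
\end{corollary}

\begin{proof}
Since $\|\Gamma_\psi\|\leq\|\psi\|_{L^\infty}$, the symbols with compact $\Gamma_\psi$ form a closed subspace of $C(\Ob)$. It contains $C_c^\infty(\Omega)$ by Montel's theorem. By a partition of unity, it remains to treat $\psi\in C_c^\infty(U)$, with $U$ as in Proposition \ref{prop:local}.

Given $\eps>0$, take $T$ and $a$ from that proposition with $M=1$. For $f\in A(\Omega)$, we have $\Gamma_af=(af-Tf)+A(\Omega)$. Thus $\Gamma_a$ factors through the compact embedding $C^{1/2}(\Ob)\subset C(\Ob)$. Since $\|\Gamma_\psi-\Gamma_a\|\leq\eps$ and $\eps$ is arbitrary, $\Gamma_\psi$ is compact.
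\end{proof}

\end{document}
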